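\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoremA}{Theorem}
\newtheorem{corollaryA}[theoremA]{Corollary}
\renewcommand{\thetheoremA}{\Alph{theoremA}}

\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\scal}[2]{\langle{#1},{#2}\rangle}
\newcommand{\real}[1]{{\bf R}^{#1}}
\newcommand{\sphere}[1]{{\bf S}^{#1}}
\newcommand{\proj}[1]{{\bf RP}^{#1}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\cA}{{\mathcal A}}

\begin{document}

\title[Stable minimal hypersurfaces of real projective spaces]
{A Bernstein theorem for stable minimal hypersurfaces of real projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete minimal hypersurfaces of space forms which are allowed to be one-sided. We prove that a complete stable minimal hypersurface immersed in $\proj4$ or $\proj5$ is a projective hyperplane, and that spheres of dimension at most $6$ contain no complete stable minimal hypersurface. In the same spaces, finite Morse index implies compactness. No assumption is made on volume growth, curvature or topology. In higher dimensions the conclusions hold when the volume growth is subexponential. The main tool is an $L^1$ estimate for a Dirac operator, which needs no choice of a unit normal. We also obtain restrictions on one-sided stable hypersurfaces of $\real4$ and $\real5$.
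\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Setting and definitions}

Let $M^{n+1}$, $n\geq 2$, be Euclidean space $\real{n+1}$, the unit sphere $\sphere{n+1}$ or the real projective space $\proj{n+1}=\sphere{n+1}/\{\pm1\}$, and let $\kappa\in\{0,1\}$ be its sectional curvature. Throughout the paper $\Sigma^n$ is a connected manifold without boundary, minimally immersed in $M$ and complete in the induced metric. If $V$ is a compactly supported normal vector field, the second variation of volume in the direction $V$ is
$$
Q(V)=\int_{\Sigma}\Big(\abs{\nabla^{\perp}V}^2-(\abs A^2+n\kappa)\abs V^2\Big),
$$
where $A$ is the shape operator. The {\it index} $\Ind(\Sigma)$ is the supremum of the dimensions of the spaces of such fields on which $Q$ is negative definite, and $\Sigma$ is {\it stable} if its index is zero.

The hypersurface is {\it two-sided} if it has a global unit normal $N$, and {\it one-sided} otherwise. In the first case one writes $V=uN$, and stability becomes an inequality for all compactly supported functions $u$. In the second case the inequality holds only for the {\it odd} functions on the two-sided double cover.

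We write $\Delta=-{\rm div}\,\nabla$, and denote by $(\cdot,\cdot)$ and $\norm{\cdot}$ the inner product and norm of $L^2$. The bottom of the spectrum of $\Sigma$ is
$$
\lambda_0(\Sigma)=\inf\{\norm{\nabla u}^2:\ u\in C^{\infty}_0(\Sigma),\ \norm u=1\}.
$$

\subsection{One-sided hypersurfaces}

The stable Bernstein problem asks whether a complete stable minimal hypersurface must be a hyperplane. For two-sided hypersurfaces of $\real{n+1}$ the answer is now known to be positive exactly when $n\leq 6$. The case $n=2$ is due to do Carmo and Peng, Fischer-Colbrie and Schoen, and Pogorelov (\cite{dCP}, \cite{FCS}, \cite{Pog}). The cases $n=3,4,5,6$ are due, in this order, to Chodosh and Li \cite{CL}, Chodosh, Li, Minter and Stryker \cite{CLMS}, Mazet \cite{Maz}, and Hong, Li and Wang \cite{HLW}. In the sphere, Catino, Mastrolia and Roncoroni \cite{CMR}, extending work of Shen and Ye \cite{SY}, showed that there are no complete two-sided stable examples when $n\leq5$.

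All these results rely on the stability inequality for arbitrary functions, or on the positive Jacobi function which it provides. Neither is available on a one-sided hypersurface. For surfaces, A. Ros \cite{Ros} overcame the difficulty by means of harmonic one-forms, and proved that $\real3$ contains no complete one-sided stable minimal surface; see also Urbano \cite{Urb} for surfaces in some three-manifolds of positive scalar curvature. For $n\geq3$ the one-sided problem in $\real{n+1}$ is among the open questions in Chodosh's survey \cite{Cho}, and we know of no classification of complete one-sided stable hypersurfaces in the other two spaces.

In projective space one-sidedness cannot be set aside, because the hyperplane $\proj n\subset\proj{n+1}$ is itself one-sided. It is stable, while its double cover is not. Ohnita \cite{Ohn} proved that it is the only {\it compact} stable minimal hypersurface. The Bernstein problem in $\proj{n+1}$ is whether compactness can be replaced by completeness.

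\subsection{Main results}

Our main theorem solves this problem up to ambient dimension $5$.

\begin{theoremA}\label{projective}
Let $\Sigma^n$ be a complete minimal hypersurface immersed in $\proj{n+1}$, with $n\leq4$. If $\Sigma$ has finite index, then it is compact. If $\Sigma$ is stable, then it is embedded as a projective hyperplane.

The same holds for $n=5$ if $\abs A$ is bounded.
\end{theoremA}

In the sphere we gain one dimension, and remove two-sidedness from the result of \cite{CMR} recalled above.

\begin{theoremA}\label{spherical}
Let $\Sigma^n$ be a complete minimal hypersurface immersed in $\sphere{n+1}$, with $n\leq5$. If $\Sigma$ has finite index, then it is compact. In particular, $\Sigma$ is never stable.
\end{theoremA}

The case $n=2$ is included because the proofs cover it; our claim of novelty concerns $n\geq 3$.

\smallskip

Both theorems come from two spectral estimates which are incompatible on a non-compact hypersurface. The first holds in all dimensions. Let $\mathcal N(a)$ be the dimension, possibly infinite, of the spectral subspace of $\Delta$ in $L^2(\Sigma)$ corresponding to the open interval $(0,a)$.

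\begin{theoremA}\label{gap}
Let $\Sigma^n$ be a complete minimal hypersurface immersed in $\sphere{n+1}$ or $\proj{n+1}$. Then
\begin{equation}\label{count}
\Ind(\Sigma)\geq\frac{2}{(n+1)(n+2)}\,\mathcal N(2n-2).
\end{equation}
In particular, if $\Sigma$ is non-compact and has finite index, then $\lambda_0(\Sigma)>0$.
\end{theoremA}

\begin{corollaryA}\label{growth}
The conclusions of Theorems \ref{projective} and \ref{spherical} hold for every $n$ if the volume of the intrinsic balls of $\Sigma$ with a fixed center grows subexponentially.
\end{corollaryA}

Theorem \ref{gap} is an adaptation of known arguments. It uses the test-functions which Savo \cite{Sav} built from one-forms on closed hypersurfaces of the sphere; see Ambrozio, Carlotto and Sharp \cite{ACS} for closed hypersurfaces of other spaces, projective spaces among them. As in the work of Impera, Rimoldi and Savo \cite{IRS} on complete $f$-minimal hypersurfaces, we apply them to gradients of functions in the low part of the spectrum.

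\smallskip

The second estimate, Theorem \ref{nogap} below, is the core of the paper: in low dimensions finite index forces $\lambda_0(\Sigma)=0$. We let the tangent vectors of $M$ act by Clifford multiplication on a fixed Euclidean space $S$, and test $Q$ on the components of $(N\cdot\chi)\otimes N$, where $\chi:\Sigma\to S$. These fields do not depend on the sign of $N$. Stability then bounds the full derivative of $\chi$ in terms of a Dirac operator $D$. If $\lambda_0(\Sigma)>0$, we can solve $D\psi=f$ for a compactly supported $f$ with non-zero integral. Testing on $\psi/\sqrt{\abs\psi}$ shows that $\psi$ is integrable, and this is incompatible with the non-zero flux of $\psi$ at infinity.

The operator $D$ is a version of Witten's hypersurface Dirac operator \cite{Wit}. Spinors have been applied to two-sided stable hypersurfaces by Bei and Pipoli \cite{BP}, by Stryker \cite{Str}, and in \cite{Spin}.

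\smallskip

The Euclidean one-sided problem is not solved here, but the method gives two restrictions on a possible counterexample.

\begin{theoremA}\label{euclidean}
Let $\Sigma^n$ be a complete minimal hypersurface of finite index immersed in $\real{n+1}$, with $n\leq4$, or with $n=5$ and $\abs A$ bounded. Then $\lambda_0(\Sigma)=0$. In particular, the orthogonal projection of $\Sigma$ on every two-dimensional plane is unbounded.
\end{theoremA}

\begin{theoremA}\label{cones}
Let $\Sigma^3$ be a compact minimal hypersurface immersed in $\sphere4$, possibly one-sided. If the cone $(0,\infty)\times\Sigma\to\real5$ is stable, then $\Sigma$ is totally geodesic.
\end{theoremA}

For two-sided cones this is a case of the theorem of Simons \cite{Sim}.

\section{Two estimates for the bottom of the spectrum}

\subsection{The structure equations and the proof of Theorem \ref{gap}}

We compute in $\real{n+2}$. When $\kappa=1$ we let $x$ be the position vector of $\Sigma$ in $\sphere{n+1}$; in the projective case this requires a local lift, and the other lift changes the sign of $x$ and of all tangent vectors of $M$. When $\kappa=0$ we view $\real{n+1}$ as a linear hyperplane of $\real{n+2}$. Let $\nu$ be the unit normal of $M$ in $\real{n+2}$, so that $\nu=x$ if $\kappa=1$ and $\nu$ is constant if $\kappa=0$.

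Let $N$ be a local unit normal of $\Sigma$ in $M$. Let $(e_i)$ be a local orthonormal frame of $\Sigma$ whose covariant derivatives vanish at the point under consideration, and let $\partial_i$ be the derivative of vector-valued functions along $e_i$. At that point
\begin{equation}\label{structure}
\partial_i\nu=\kappa e_i,\qquad \partial_iN=-Ae_i,\qquad
\partial_ie_j=\scal{Ae_i}{e_j}N-\kappa\delta_{ij}\nu .
\end{equation}
Since ${\rm tr}A=0$, the Gauss and Codazzi equations give
$$
{\rm Ric}=(n-1)\kappa-A^2,\qquad \Delta N=\abs A^2N.
$$

Our test fields will come in families. Let $W$ be a locally defined function with values in a fixed Euclidean space. Assume that it changes sign with $N$ and does not depend on the lift. If $W_{\alpha}$ are its components in an orthonormal basis, then each $W_{\alpha}N$ is a globally defined normal field. When these fields have compact support we set
\begin{equation}\label{family}
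Q[W]=\sum_{\alpha}Q(W_{\alpha}N)=\int_{\Sigma}\Big(\abs{dW}^2-(\abs A^2+n\kappa)\abs W^2\Big),
\end{equation}
where $\abs{dW}^2=\sum_i\abs{\partial_iW}^2$.

For a tangent vector field $\xi$, the function $N\wedge\xi$, with values in $\Lambda^2\real{n+2}$, is of this type. The next identity is the one underlying \cite{Sav}.

\begin{lemma}\label{wedge}
Let $\kappa=1$ and let $\xi$ be a compactly supported vector field on $\Sigma$. Then
$$
Q[N\wedge\xi]=\norm{d\xi^{\flat}}^2+\norm{{\rm div}\,\xi}^2-(2n-2)\norm{\xi}^2 .
$$
\end{lemma}

\begin{proof}
By \eqref{structure},
$$
\partial_i(N\wedge\xi)=-Ae_i\wedge\xi+N\wedge\nabla_{e_i}\xi-\scal{\xi}{e_i}N\wedge x,
$$
and the three terms are mutually orthogonal. Hence
$$
\abs{d(N\wedge\xi)}^2=\abs A^2\abs\xi^2-\abs{A\xi}^2+\abs{\nabla\xi}^2+\abs\xi^2 .
$$
The integrand in \eqref{family} is therefore $\abs{\nabla\xi}^2+{\rm Ric}(\xi,\xi)-(2n-2)\abs\xi^2$, and we conclude by the Bochner formula.
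\end{proof}

{\it Proof of Theorem \ref{gap}}. We may assume that the index is finite. The quadratic form
$$
q(u)=\norm{\Delta u}^2-(2n-2)(\Delta u,u)
$$
is negative definite on the spectral subspace of $(0,2n-2)$, and is continuous in the graph norm of $\Delta$. As $\Sigma$ is complete, $C^{\infty}_0(\Sigma)$ is dense in the domain of $\Delta$ for this norm (see \cite{Che}). So, for every integer $k\leq\mathcal N(2n-2)$, there is a $k$-dimensional space $F\subset C^{\infty}_0(\Sigma)$ on which $q$ is negative definite.

Each $u\in F$ determines $\binom{n+2}{2}$ normal fields $V_{\alpha}(u)=(N\wedge\nabla u)_{\alpha}N$, and Lemma \ref{wedge} gives $\sum_{\alpha}Q(V_{\alpha}(u))=q(u)$. All these fields lie in a finite-dimensional space, which has a subspace $U$ of codimension at most $\Ind(\Sigma)$ where $Q\geq0$. If $k>\binom{n+2}{2}\Ind(\Sigma)$, some non-zero $u\in F$ has $V_{\alpha}(u)\in U$ for all $\alpha$. Then $q(u)\geq0$, which is impossible. This proves \eqref{count}.

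Thus the spectrum of $\Delta$ meets $(0,2n-2)$ in a finite set, and $0$ can belong to it only as an eigenvalue. An $L^2$ harmonic function on a complete manifold is constant. On the other hand, a complete non-compact minimal submanifold of a compact manifold has infinite volume (see \cite{Fre}). Hence $\lambda_0(\Sigma)>0$ if $\Sigma$ is non-compact. \qed

\subsection{A vanishing theorem and the proof of Theorems \ref{projective}, \ref{spherical} and \ref{euclidean}}

Here is the opposite estimate.

\begin{theorem}\label{nogap}
Let $\Sigma^n$ be a complete minimal hypersurface of finite index immersed in $M=\real{n+1}$, $\sphere{n+1}$ or $\proj{n+1}$. Assume one of the following:
\begin{itemize}
\item[(a)] $n\leq4$;
\item[(b)] $n=5$ and $\abs A$ is bounded;
\item[(c)] $n=5$ and $M=\sphere6$.
\end{itemize}
Then $\lambda_0(\Sigma)=0$.
\end{theorem}

Its proof occupies Section \ref{proofnogap}. We first draw the consequences.

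\medskip

{\it Proof of Theorems \ref{projective} and \ref{spherical}}. If the index is finite, Theorems \ref{gap} and \ref{nogap} together show that $\Sigma$ is compact. The compact case is classical (\cite{Sim}, \cite{Ohn}), and we recall the argument to show that it applies to one-sided immersions.

In the sphere we can take $W=N$ in \eqref{family}. We get $Q[N]=-n\,{\rm vol}(\Sigma)$, so $\Sigma$ is unstable.

In projective space we take $W=x\otimes N$. Since $\abs{dW}^2=n+\abs A^2$, we have $Q[W]=0$. If $\Sigma$ is stable, each $W_{\alpha}N$ minimizes $Q$, and so solves the Jacobi equation:
$$
0=\Delta W-(\abs A^2+n)W=2\sum_ie_i\otimes Ae_i .
$$
Hence $A=0$, and $\Sigma$ covers a hyperplane. The double cover $\sphere n$ is two-sided and has $Q(N)<0$, so the covering is trivial. Conversely, $\proj n$ is stable: its normal fields correspond to odd functions on $\sphere n$, and these satisfy $\norm{\nabla u}^2\geq n\norm u^2$. \qed

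\medskip

{\it Proof of Corollary \ref{growth}}. Let $B_r$ be the intrinsic balls with a fixed center. Testing $\lambda_0=\lambda_0(\Sigma)$ on a $1$-Lipschitz function equal to $1$ on $B_r$ and to $0$ outside $B_{r+1}$, we find ${\rm vol}(B_{r+1})\geq(1+\lambda_0){\rm vol}(B_r)$. Subexponential growth therefore gives $\lambda_0=0$, and this replaces Theorem \ref{nogap} in the previous proof. \qed

\medskip

{\it Proof of Theorem \ref{euclidean}}. The first assertion is contained in Theorem \ref{nogap}. Suppose that two orthonormal coordinates satisfy $x_1^2+x_2^2\leq R^2$ on $\Sigma$, and set $X=x_1\nabla x_1+x_2\nabla x_2$. Then $\abs X\leq R$ and ${\rm div}X=\abs{\nabla x_1}^2+\abs{\nabla x_2}^2\geq1$. For $u\in C_0^{\infty}(\Sigma)$ we obtain
$$
\norm u^2\leq\int_{\Sigma}u^2\,{\rm div}X\leq2R\norm u\,\norm{\nabla u}.
$$
So $\lambda_0(\Sigma)\geq1/(4R^2)$, a contradiction. \qed

\section{Proof of Theorem \ref{nogap}}\label{proofnogap}

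\subsection{The test fields and the main identity}

Let $S=\Lambda^*\real{n+2}$ with its standard inner product. For $y\in\real{n+2}$ let $\gamma(y)=y\wedge\,\cdot\,-i_y$. This is a skew-symmetric endomorphism of $S$, and
$$
\gamma(y)\gamma(z)+\gamma(z)\gamma(y)=-2\scal yz .
$$
For a vector $X$ tangent to $M$ we define
$$
c(X)=\gamma(X)\gamma(\nu).
$$
In the projective case both factors change sign with the lift, so $c(X)$ is well defined. As $X$ is orthogonal to $\nu$, the endomorphism $c(X)$ is skew-symmetric, and
\begin{equation}\label{clifford}
c(X)c(Y)=\gamma(X)\gamma(Y),\qquad c(X)c(Y)+c(Y)c(X)=-2\scal XY .
\end{equation}
In particular $\scal{c(X)s}{c(Y)s}=\scal XY\abs s^2$ for $s\in S$. We abbreviate $c_i=c(e_i)$.

On functions $\chi:\Sigma\to S$ we consider the first order operators
$$
D\chi=\sum_ic_i\,\partial_i\chi,\qquad \cA\chi=\sum_ic(Ae_i)c(N)\,\partial_i\chi .
$$
Both are globally defined, since $A$ changes sign with $N$. The function $W=c(N)\chi$ is admissible in \eqref{family}, and the second fundamental form disappears from the resulting expression.

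\begin{lemma}\label{main}
For every $\chi\in C^{\infty}_0(\Sigma,S)$ one has
$$
Q[c(N)\chi]=2\norm{D\chi}^2-2n\kappa(D\chi,\chi)-\norm{d\chi}^2 .
$$
\end{lemma}

\subsection{The Clifford computations and the proof of Lemma \ref{main}}

\begin{lemma}\label{weitz}
The operator $D$ is elliptic and formally self-adjoint, and
\begin{equation}\label{square}
D^2=\Delta+\cA+(n-1)\kappa D .
\end{equation}
\end{lemma}

\begin{proof}
Ellipticity follows from \eqref{clifford}. From \eqref{structure} and \eqref{clifford} we get
$$
\partial_ic_j=\scal{Ae_i}{e_j}c(N)+\kappa(\delta_{ij}+c_jc_i).
$$
By minimality $\sum_i\partial_ic_i=0$. Since the $c_i$ are skew-symmetric, $D$ is formally self-adjoint. Next,
$$
D^2\chi=\sum_{i,j}c_ic_j\,\partial_i\partial_j\chi+\sum_{i,j}c_i(\partial_ic_j)\,\partial_j\chi .
$$
The first sum is $\Delta\chi$. For fixed $j$ we have
$$
\sum_ic_i(\delta_{ij}+c_jc_i)=\sum_{i\neq j}c_ic_jc_i=(n-1)c_j,
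$$
so the second sum is $\cA\chi+(n-1)\kappa D\chi$.
\end{proof}

{\it Proof of Lemma \ref{main}}. By \eqref{structure} and \eqref{clifford},
$$
\partial_i\big(c(N)\chi\big)=c(N)\partial_i\chi-c(Ae_i)\chi+\kappa\,c(N)c_i\chi .
$$
Summed over $i$, the squared norms of the three terms are $\abs{d\chi}^2$, $\abs A^2\abs\chi^2$ and $n\kappa\abs\chi^2$. For the mixed products we have
\begin{align*}
-\sum_i\scal{c(N)\partial_i\chi}{c(Ae_i)\chi}&=\scal{\cA\chi}{\chi},\\
\sum_i\scal{c(N)\partial_i\chi}{c(N)c_i\chi}&=-\scal{D\chi}{\chi},\\
\sum_i\scal{c(Ae_i)\chi}{c(N)c_i\chi}&=0,
\end{align*}
the last one because $A$ is symmetric and $c(N)$ is skew-symmetric. Therefore
$$
Q[c(N)\chi]=\norm{d\chi}^2+2(\cA\chi,\chi)-2\kappa(D\chi,\chi).
$$
On the other hand, \eqref{square} gives
\begin{equation}\label{integrated}
(\cA\chi,\chi)=\norm{D\chi}^2-\norm{d\chi}^2-(n-1)\kappa(D\chi,\chi),
\end{equation}
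and the lemma follows by substitution. \qed

\medskip

We also need the refined Kato inequality for Dirac operators (see \cite{CGH}), in a form which keeps track of the remainder.

\begin{lemma}\label{kato}
Let $\psi$ solve $D\psi=\mu\psi$ on an open subset of $\Sigma$, with $\mu$ a real constant. For $\epsilon>0$ put $v=(\abs\psi^2+\epsilon^2)^{1/2}$, and define the function $E$ by
$$
\abs{d\psi}^2=\frac{n}{n-1}\abs{\nabla v}^2+\frac{\mu^2}{n}\abs\psi^2+E .
$$
Then $E\geq0$ and $\abs{\scal{\cA\psi}{\psi}}\leq\abs A\,\abs\psi\sqrt E$.
\end{lemma}

\begin{proof}
Where $\psi=0$ we have $\nabla v=0$, and both assertions are clear. Elsewhere let $X=\nabla\log\abs\psi$, with components $X_i$, and define $T_i\in S$ by
\begin{equation}\label{split}
\partial_i\psi=T_i+P_i-\frac{\mu}{n}c_i\psi,\qquad
P_i=\frac{1}{n-1}\Big(nX_i\psi+c_ic(X)\psi\Big).
\end{equation}
Using \eqref{clifford} one finds
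$$
\sum_ic_iP_i=0,\qquad \scal{P_i}{\psi}=X_i\abs\psi^2,\qquad
\sum_i\abs{P_i}^2=\frac{n}{n-1}\abs X^2\abs\psi^2 .
$$
It follows that $\sum_ic_iT_i=0$ and $\scal{T_i}{\psi}=0$. These relations show that the three families $(T_i)$, $(P_i)$ and $(c_i\psi)$ are mutually orthogonal in $S^n$. Hence
$$
\abs{d\psi}^2=\sum_i\abs{T_i}^2+\frac{n}{n-1}\big\lvert\nabla\abs\psi\big\rvert^2+\frac{\mu^2}{n}\abs\psi^2 .
$$
As $\abs{\nabla v}\leq\big\lvert\nabla\abs\psi\big\rvert$, we get $E\geq\sum_i\abs{T_i}^2$.

Now insert \eqref{split} in $\scal{\cA\psi}{\psi}$. The terms beginning with $c_i$ do not contribute, because $\sum_ic(Ae_i)c(N)c_i=({\rm tr}A)\,c(N)=0$. Neither does the term $X_i\psi$, because $c(AX)c(N)$ is skew-symmetric. We are left with $\sum_i\scal{c(Ae_i)c(N)T_i}{\psi}$, and we apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{nogap}}

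Suppose that $\lambda_0=\lambda_0(\Sigma)$ is positive. Then $\Sigma$ has infinite volume, since otherwise the constants would be $L^2$ eigenfunctions with eigenvalue $0$.

By completeness there are cut-off functions $\zeta_k\in C_0^{\infty}(\Sigma)$ with $0\leq\zeta_k\leq1$ and $\sup\abs{\nabla\zeta_k}\to0$, which are eventually equal to $1$ on each compact set. In particular $C_0^{\infty}(\Sigma,S)$ is dense in the Sobolev space $H^1=W^{1,2}(\Sigma,S)$.

Fix a unit vector $s\in S$ and set
$$
\mu=0,\quad\sigma=s\quad\text{in cases (a) and (b)};\qquad
\mu=n,\quad\sigma=\gamma(x)s\quad\text{in case (c)}.
$$
Write $D_{\mu}=D-\mu$. In case (c) we have $D\sigma=\sum_i\gamma(e_i)\gamma(x)\gamma(e_i)s=n\sigma$. Thus, in all cases,
\begin{equation}\label{sigma}
D_{\mu}\sigma=0,\qquad\abs\sigma=1,\qquad\mu(\mu-n\kappa)=0 .
\end{equation}

\medskip

{\bf Step 1.} {\it The operator $D_{\mu}:H^1\to L^2$ has finite-dimensional kernel, and its range is the orthogonal complement of the kernel.}

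\smallskip

There is a compact set $K$ outside which $\Sigma$ is stable. Otherwise we could find infinitely many normal fields with disjoint compact supports and $Q<0$, and the index would be infinite. By Lemma \ref{main} and \eqref{sigma},
\begin{equation}\label{korn}
\norm{d\chi}^2\leq2\norm{D_{\mu}\chi}^2+2(2\mu-n\kappa)(D_{\mu}\chi,\chi)
\end{equation}
for $\chi\in C^{\infty}_0(\Sigma\setminus K,S)$. By density, this holds for all $\chi\in H^1$ vanishing near $K$. Together with $\lambda_0\norm\chi^2\leq\norm{d\chi}^2$, it gives $\norm\chi_{H^1}\leq C\norm{D_{\mu}\chi}$ for such $\chi$.

The rest is the standard argument for operators which are invertible at infinity, as in \cite{GL}. A partition of unity and the interior elliptic estimate yield a compact domain $K'$ such that
\begin{equation}\label{fredholm}
\norm\chi_{H^1}\leq C\big(\norm{D_{\mu}\chi}+\norm\chi_{L^2(K')}\big)
\qquad\text{for all }\chi\in C_0^{\infty}(\Sigma,S).
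\end{equation}
A formally self-adjoint first order operator on a complete manifold, whose symbol is bounded on unit covectors, is essentially self-adjoint \cite{Che}. So the closure of $D_{\mu}$ is self-adjoint, and by \eqref{fredholm} its domain is $H^1$. By \eqref{fredholm} and Rellich's theorem its kernel is finite-dimensional and its range is closed. The claim follows.

\medskip

{\bf Step 2.} {\it There are $f\in C^{\infty}_0(\Sigma,S)$ and a smooth $\psi\in H^1$ such that}
\begin{equation}\label{source}
D_{\mu}\psi=f,\qquad\int_{\Sigma}\scal f\sigma\neq0 .
\end{equation}

Let $\psi_1,\dots,\psi_l$ be a basis of the kernel. Suppose that the functional $f\mapsto\int_{\Sigma}\scal f\sigma$ on $C^{\infty}_0(\Sigma,S)$ vanishes whenever all the functionals $f\mapsto(f,\psi_j)$ do. Then it is a linear combination of them, so $\sigma$ is a linear combination of the $\psi_j$ and lies in $L^2$. This is impossible, as $\abs\sigma=1$ and the volume is infinite.

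Hence some $f$ is orthogonal to the kernel and has $\int_{\Sigma}\scal f\sigma\neq0$. Step 1 provides $\psi$, which is smooth by elliptic regularity.

\medskip

{\bf Step 3.} {\it We test \eqref{korn} on a regularization of $\psi/\sqrt{\abs\psi}$.}

\smallskip

Fix a smooth function $0\leq\eta\leq1$ which vanishes near $K\cup{\rm supp}f$ and equals $1$ outside a compact set. For $0<\epsilon\leq1$ define
$$
v=(\abs\psi^2+\epsilon^2)^{1/2},\qquad u=\sqrt v,\qquad\phi=\frac{\eta}{u},\qquad\chi=\phi\psi,
\qquad G=\int_{\Sigma}\eta^2\abs{\nabla u}^2 .
$$
Then
\begin{equation}\label{gradients}
\phi\nabla v=2\eta\nabla u,\qquad v\nabla\phi=u\nabla\eta-\eta\nabla u .
\end{equation}
Since $u\geq\sqrt\epsilon$ and $\abs{\nabla v}\leq\abs{d\psi}$, the function $\phi$ is bounded and both fields in \eqref{gradients} are in $L^2$. In particular $G$ is finite and $\chi\in H^1$.

From now on $C$ and $O(1)$ denote quantities bounded independently of $\epsilon$. As $\nabla\eta$ has compact support, $u^2\leq\abs\psi+1$ and $2u\abs{\nabla u}\leq\abs{d\psi}$, we have
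$$
\int_{\Sigma}u^2\abs{\nabla\eta}^2=O(1),\qquad\int_{\Sigma}\eta u\scal{\nabla u}{\nabla\eta}=O(1).
$$

Because $\phi f=0$, we have $D_{\mu}\chi=c(\nabla\phi)\psi$, which is pointwise orthogonal to $\chi$. So \eqref{korn} and \eqref{gradients} give
\begin{equation}\label{upper}
\norm{d\chi}^2\leq2\norm{D_{\mu}\chi}^2,\qquad
\norm{D_{\mu}\chi}^2=\int_{\Sigma}\abs\psi^2\abs{\nabla\phi}^2\leq\int_{\Sigma}v^2\abs{\nabla\phi}^2\leq G+C .
\end{equation}
In particular,
\begin{equation}\label{poincare}
\lambda_0\norm\chi^2\leq2G+C .
\end{equation}
Next we expand $\abs{d\chi}^2$, using $\scal{\partial_i\psi}{\psi}=v\,\partial_iv$. By Lemma \ref{kato}, applied outside ${\rm supp}f$, and by \eqref{gradients},
\begin{equation}\label{lower}
\begin{aligned}
\norm{d\chi}^2-\norm{D_{\mu}\chi}^2
&=\int_{\Sigma}\Big(\phi^2\abs{d\psi}^2+2\scal{\phi\nabla v}{v\nabla\phi}\Big)\\
&=\int_{\Sigma}\phi^2E+\frac{\mu^2}{n}\norm\chi^2+\Big(\frac{4n}{n-1}-4\Big)G+O(1).
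\end{aligned}
\end{equation}
By \eqref{upper} the left-hand side is at most $G+C$. We arrive at
\begin{equation}\label{key}
\int_{\Sigma}\phi^2E+\frac{\mu^2}{n}\norm\chi^2+\frac{5-n}{n-1}\,G\leq C .
\end{equation}
This is where the dimension enters: for $n\leq5$ all three terms are non-negative.

\medskip

{\bf Step 4.} {\it The function $\psi$ is integrable.}

\smallskip

We claim that $\norm\chi\leq C$. In case (a), inequality \eqref{key} bounds $G$, and we use \eqref{poincare}. In case (c) we have $\mu\neq0$, and \eqref{key} bounds $\norm\chi$ directly.

In case (b) we have $\mu=0$, and \eqref{integrated} extends to $H^1$ because $\abs A$ is bounded. Moreover $\scal{D\chi}{\chi}=0$, and $\scal{\cA\chi}{\chi}=\phi^2\scal{\cA\psi}{\psi}$ since $c(A\nabla\phi)c(N)$ is skew-symmetric. By Lemma \ref{kato} and \eqref{key},
$$
\norm{d\chi}^2-\norm{D\chi}^2=-\int_{\Sigma}\phi^2\scal{\cA\psi}{\psi}
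\leq\sup\abs A\,\Big(\int_{\Sigma}\phi^2E\Big)^{1/2}\norm\chi\leq C\norm\chi .
$$
By \eqref{lower} the left-hand side is at least $G-C$. Now \eqref{poincare} gives $\lambda_0\norm\chi^2\leq C\norm\chi+C$, and the claim follows in this case too.

Finally, $\abs\chi^2=\eta^2\abs\psi^2/v$ increases to $\eta^2\abs\psi$ as $\epsilon$ decreases to $0$. By monotone convergence $\eta^2\abs\psi$ is integrable, and hence so is $\abs\psi$.

\medskip

{\bf Step 5.} For $k$ large, $\zeta_k=1$ on the support of $f$. Integrating by parts and using $D_{\mu}\sigma=0$, we find
$$
\int_{\Sigma}\scal f\sigma=(D_{\mu}\psi,\zeta_k\sigma)=\int_{\Sigma}\scal{\psi}{c(\nabla\zeta_k)\sigma}.
$$
The last integral is bounded by $\sup\abs{\nabla\zeta_k}\int_{\Sigma}\abs\psi$, which tends to $0$. This contradicts \eqref{source}. Hence $\lambda_0(\Sigma)=0$, and the theorem is proved. \qed

\section{Cones: proof of Theorem \ref{cones}}

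If $\Sigma$ is two-sided, we apply the theorem of Simons \cite{Sim}: for $n\leq5$, the cone over a compact two-sided minimal hypersurface of $\sphere{n+1}$ is stable only if the hypersurface is totally geodesic. It remains to show that $\Sigma$ cannot be one-sided.

Let $V$ be a normal field of $\Sigma$ and let $g\in C_0^{\infty}(0,\infty)$. The second variation of the cone in the direction $g(r)V$ is
$$
\norm V^2\int_0^{\infty}(g')^2r^3\,dr+\Big(Q(V)+3\norm V^2\Big)\int_0^{\infty}g^2r\,dr .
$$
The infimum of the ratio of the first integral to the second is the Hardy constant $1$. So the stability of the cone implies
\begin{equation}\label{conestable}
Q(V)\geq-4\norm V^2\qquad\text{for all }V.
\end{equation}

Suppose that $\Sigma$ is one-sided. As $\sphere4$ is orientable, $\Sigma$ is not, and $b_3(\Sigma)=0$. The Euler characteristic of a closed three-manifold vanishes, so $b_1(\Sigma)=1+b_2(\Sigma)>0$. Let $\xi\neq0$ be a vector field dual to a harmonic one-form, and put $W=N\wedge\xi$.

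Lemma \ref{wedge} with $n=3$ gives $Q[W]=-4\norm W^2$. Hence every field $W_{\alpha}N$ realizes equality in \eqref{conestable}, and the Euler--Lagrange equation reads
$$
\Delta W=(\abs A^2-1)W .
$$
In particular $\Delta W$ belongs to $N\wedge\real5$. On the other hand, by \eqref{structure} and $\Delta N=\abs A^2N$,
$$
\Delta W\equiv-2\sum_i\partial_iN\wedge\partial_i\xi\equiv2\sum_iAe_i\wedge\nabla_{e_i}\xi-2A\xi\wedge x
\pmod{N\wedge\real5}.
$$
The component in $T\Sigma\wedge x$ must vanish, so $A\xi=0$. Then ${\rm Ric}(\xi,\xi)=2\abs\xi^2$, and the Bochner formula gives $\norm{\nabla\xi}^2+2\norm\xi^2=0$. This contradicts $\xi\neq0$. \qed

\end{document}
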